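\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\R{\mathbb R}
\newcommand\Ex{\operatorname{Ex}}
\newcommand\Len{\operatorname{Len}}
\newcommand\diam{\operatorname{diam}}

\begin{document}

\title{On the Minimum Length of a Clasp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A clasp consists of two ropes hooked around each other and pulled in
opposite directions. Explicit critical configurations for this problem
are known, and have been presumed to minimize length. We prove that they
do, and that they are the only minimizers. This holds for every opening
angle, both for Gehring's distance constraint and for rope of the usual
thickness, and no planarity or symmetry is assumed. We also obtain a sharp
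bound for the length of two linked closed curves in terms of their diameter.
\end{abstract}

\section*{Introduction}

What shape do two ropes take when they are hooked together and pulled
taut? Give the ropes unit diameter, and attach both ends of one to a
ceiling and both ends of the other to a floor. The obvious guess is that
each rope follows a unit semicircle around the tip of the other. This
\emph{naive clasp} is longer than twice the height of the room by
$2\pi-2\approx4.283$.

The guess is wrong. Starostin~\cite{Sta} and, independently, Cantarella,
Fu, Kusner, Sullivan and Wrinkle~\cite{CFKSW} found a shorter clasp, with
excess about $4.263$, in which a small gap opens between the tips.
It is shown in~\cite{CFKSW} to be critical for Gehring's constraint, which
asks only that the two core curves stay at unit distance. Its curvature is
unbounded. Cantarella, Fu, Kusner and Sullivan~\cite{CFKS} later found the
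critical clasp for the usual notion of thickness, which also bounds
curvature. Both papers allow the ends of each rope to spread apart at an
angle. The same kind of arc appears in the critical Borromean rings
of~\cite{CFKSW}, and in computations of tightly woven fabric~\cite{BA}.

Criticality is a first-order condition, and these papers leave open
whether the critical clasps are the shortest. To our knowledge no proof has
appeared since. The classical sharp results are the solution of Gehring's
link problem~\cite{ES,Oss} and its extension by Cantarella, Kusner and
Sullivan~\cite{CKS} to chains and similar links. In those minimizers every
curved piece is a circular arc around a single point of another component.
In the clasp, the point of contact moves along both ropes at once.

We prove that the critical clasps minimize length (Theorem~\ref{thm:min})
and are the only minimizers (Theorem~\ref{thm:unique}). For Gehring's
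constraint with parallel ends, the minimum excess is
\[
 2\int_0^1\sqrt{\frac{1-u^2(1-u)^2}{(1-u^2)\,\bigl(1-(1-u)^2\bigr)}}\;du
 \approx 4.263 .
\]
It follows that two linked closed curves at unit distance have total length
greater than twice the diameter of their union plus this constant, which
cannot be improved (Theorem~\ref{thm:diam}).

The idea of unrolling comes from~\cite{CKS}. There a curve is spanned by an
intrinsically flat cone. Any linked curve must puncture the cone, and
unrolling the cone leaves a problem in the plane. We use the flat cone
with apex at infinity, that is, a vertical cylinder. Unrolling one rope
around one puncture is not enough, however, since we must unroll both ropes
and keep track of the distances between them. We therefore apply a
puncture argument to two auxiliary curves, traced by midpoints of chords
(Lemma~\ref{lem:balance}). The puncture selects a center on each rope.
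When the ropes are folded at these centers and unrolled, some distances may
shrink, but a loss on one part of the clasp is repaid on another
(Lemma~\ref{lem:exchange}).

Two further ingredients are classical. Measuring a curve from the midpoint
of a chord is the device in Horn's proof of Fenchel's theorem~\cite{Horn},
and our planar estimate is a form of Cauchy's formula for perimeter.

\section{Definitions of Clasps}\label{sec:def}

Fix $0<\tau\le1$ and $0\le\lambda\le\frac12$, and set
\[
 c=\sqrt{1-\tau^2},\qquad \nu_\pm=(\pm c,0,\tau),\qquad
 \mu_\pm=(0,\pm c,-\tau).
\]
We call the third coordinate \emph{height}. A \emph{$(\tau,\lambda)$-clasp}
is a pair of curves $A,B\colon\R\to\R^3$, parametrized by arclength, such that:
\begin{enumerate}
\item for large $s$, the points $A(\pm s)$ run along rays with directions
 $\nu_\pm$, and the points $B(\pm s)$ run along rays with directions $\mu_\pm$;
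\item $|A(s)-B(t)|\ge1$ for all $s$ and $t$;
\item the linking number of $A$ and $B$ is nonzero;
\item if $\lambda>0$, both curves are $C^{1,1}$ with curvature at most $1/\lambda$.
\end{enumerate}
The linking number is computed by closing $A$ with an arc higher than all
of $B$, and $B$ with an arc lower than all of $A$. As long as the curves
stay disjoint, it is unchanged by compactly supported homotopies and by
vertical translation of $A$. The curves need not be embedded.

The case $\lambda=0$ is Gehring's constraint. For rope of unit diameter in
the usual sense, one requires curvature at most $2$ and all doubly critical
distances at least $1$; compare~\cite[Lemma~1]{CKS}. (A distance is doubly
critical if the chord is perpendicular to the curves at both ends.) We call
a $(\tau,\frac12)$-clasp \emph{thick} if it meets this further condition.

The \emph{excess length} of $A$ is
\[
 \Ex(A)=2s-\langle\nu_+,A(s)\rangle-\langle\nu_-,A(-s)\rangle
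 \qquad\text{for large }s.
\]
This does not depend on $s$, or on the origin of the parametrization.
We define $\Ex(B)$ in the same way using $\mu_\pm$, and put
$\Ex(A,B)=\Ex(A)+\Ex(B)$.

The problem is usually posed in the convex region $\Delta$ where
$\langle\nu_\pm,\cdot\rangle\le H$ and $\langle\mu_\pm,\cdot\rangle\le H$.
This is a slab if $\tau=1$ and a tetrahedron otherwise. One considers two
linked arcs in $\Delta$ whose four ends slide on the four planes; for
$\lambda>0$ we require the arcs to meet the planes perpendicularly.
Extend such arcs by outward normal rays. Nearest-point projection to
$\Delta$ does not increase distances and collapses each ray to its endpoint,
so the extended curves are still at least unit distance apart. They form a
clasp whose excess is the total length of the arcs minus $4H$. Thus our
results solve the bounded problem whenever $\Delta$ is large enough to hold
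the minimizer.

\section{The Critical Clasps}\label{sec:model}

We first construct the curves of~\cite{CFKSW,CFKS} in the form we need.
Our proofs use no result from those papers.

For $0\le u<1$ let $X(u)=u/\sqrt{1-u^2}$, the slope of a line at angle
$\arcsin u$. Throughout, $v$ denotes $\tau-u$. For $0<u<\tau$ put
\[
 S(u)=\sqrt{1-u^2v^2},\qquad
 R(u)=\sqrt{1+X(u)^2+X(v)^2}=\frac{S(u)}{\sqrt{1-u^2}\sqrt{1-v^2}} .
\]
For $0<u\le\tau/2$ define
\begin{equation}\label{eq:Lambda}
 \Lambda(u)=\frac{R(u)-\sqrt{1+X(v)^2}}{\sqrt{1+X(u)^2}-1}
 =\sqrt{1-v^2}\;\frac{1+\sqrt{1-u^2}}{S(u)+\sqrt{1-u^2}} .
\end{equation}
The second expression gives
\begin{equation}\label{eq:Lbounds}
 \sqrt{1-v^2}\le\Lambda(u)\le\sqrt{1-v^2}\big/S(u).
\end{equation}
It also shows that $\Lambda$ is strictly increasing. Indeed, the first factor
increases strictly, and the second is the reciprocal of
$1-(1-S)/(1+\sqrt{1-u^2})$, where $S$ decreases on $(0,\tau/2]$.
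We have $\Lambda(0^+)=c$ and $\Lambda(\tau/2)\ge\sqrt3/2$.

If $\lambda\le c$, set $u_0=0$. Otherwise let $u_0\in(0,\tau/2)$ be the
solution of $\Lambda(u_0)=\lambda$. Write
\[
 v_0=\tau-u_0,\qquad \alpha=\arcsin u_0,\qquad \beta=\arcsin v_0 .
\]
By~\eqref{eq:Lbounds},
\begin{equation}\label{eq:v0}
 v_0\ge\sqrt3/2\quad\text{whenever }u_0>0 .
\end{equation}
Now define
\[
 x(u)=\begin{cases}
  \lambda u, & 0\le u<u_0,\\[2pt]
  X(u)/R(u)=u\sqrt{1-v^2}\big/S(u), & u_0\le u\le v_0,\\[2pt]
  u, & v_0<u\le\tau .
 \end{cases}
\]
We call these three ranges the \emph{kink}, the \emph{middle} and the
\emph{shoulder}. In the middle range,
\begin{equation}\label{eq:radius}
 x'(u)=\frac{1-v^2+uv(1-u^2)}{\sqrt{1-v^2}\;S(u)^3}
 \ge\frac{\sqrt{1-v^2}}{S(u)}\ge\frac{\sqrt{1-v_0^2}}{S(u_0)}\ge\lambda ,
\end{equation}
and $x'$ is bounded because $u\le1-v$. When $u_0>0$, the jumps of $x$ at
$u_0$ and $v_0$ are upward, by~\eqref{eq:Lbounds} and the inequality
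$\sqrt{1-u_0^2}\le S(u_0)$.

Let $\Gamma$ be the convex curve in the $(x,z)$-plane, symmetric about the
$z$-axis, whose tangent makes angle $\arcsin u$ with the horizontal at
abscissa $x(u)$. The jumps of $x$ are filled by straight segments, and from
abscissa $\tau$ the curve continues as a ray with direction $(c,\tau)$.
The radius of curvature of the curved pieces is $x'(u)$. So $\Gamma$ is
$C^1$, with curvature at most $1/\lambda$ if $\lambda>0$.

For $0\le u<\tau$ consider the support function
\[
 g(u)=\max_{(x,z)\in\Gamma}\bigl(X(u)x-z\bigr),
\]
which satisfies $dg=x\,dX$. We fix the height of $\Gamma$ by requiring
$2g(\tau/2)=R(\tau/2)$. Differentiating in $u$ then shows that
\begin{equation}\label{eq:middle}
 g(u)+g(v)=R(u)\qquad\text{in the middle range.}
\end{equation}
On the kink, $g(u)=g(0)+\lambda\bigl(\sqrt{1+X(u)^2}-1\bigr)$. On the
shoulder, $g(u)-\sqrt{1+X(u)^2}$ is constant. Evaluating the constant at
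$v_0$ with~\eqref{eq:Lambda} and~\eqref{eq:middle} gives
\begin{equation}\label{eq:shoulder}
 g(u)+g(0)=\sqrt{1+X(u)^2}\qquad\text{for }v_0\le u<\tau .
\end{equation}

\begin{lemma}\label{lem:support}
For all $u,u'\in[0,\tau)$ we have
$g(u)+g(u')\ge\sqrt{1+X(u)^2+X(u')^2}$.
\end{lemma}

\begin{proof}
Let $D(u,u')$ be the left side minus the right. As a function of $X=X(u)$,
its derivative is
\[
 x(u)-\frac{X}{\sqrt{1+X^2+X(u')^2}} .
\]
In the middle range this is nonpositive for $u\le\tau-u'$ and nonnegative
for $u\ge\tau-u'$. So if $u$ and $u'$ both lie in the middle range, then
$D(u,u')\ge D(\tau-u',u')=0$. When $u_0=0$, this and continuity finish the proof.

Suppose $u_0>0$. On the shoulder $D$ is nondecreasing in $u$, and on the
kink it is a concave function of $\sqrt{1+X^2}$. The same holds in the
variable $u'$. It therefore suffices to take $u$ and $u'$ in
$\{0\}\cup[u_0,v_0]$. For $u\in[u_0,v_0]$ we have $D(u,0)\ge D(v_0,0)=0$
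by~\eqref{eq:shoulder}. Finally,
$D(0,0)=D(u_0,0)+(1-\lambda)(\sec\alpha-1)\ge0$.
\end{proof}

The \emph{critical clasp} is the pair
\[
 A_0=\{(x,0,z):(x,z)\in\Gamma\},\qquad B_0=\{(0,y,-z):(y,z)\in\Gamma\}.
\]

\begin{proposition}\label{prop:model}
The critical clasp is a $(\tau,\lambda)$-clasp. For $\lambda=\frac12$ it is thick.
\end{proposition}

\begin{proof}
Let $\Omega$ be the intersection of the half-spaces
\[
 \pm X(u)\,x\pm X(u')\,y-z\le g(u)+g(u'),\qquad 0\le u,u'<\tau .
\]
Every difference of a point of $A_0$ and a point of $B_0$ lies on
$\partial\Omega$. By Lemma~\ref{lem:support}, $\Omega$ contains the unit
ball, so the two curves are at least unit distance apart.

The curve $B_0$ crosses the plane of $A_0$ once, at height $g(0)\ge\frac12$.
This point lies above the tip of $A_0$, so the linking number is $\pm1$.

A doubly critical chord of the plane curve $\Gamma$ joins points with
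distinct parallel tangent lines. Since $\Gamma$ is convex and turns through
at most $\pi$, such a chord exists only for $\tau=1$, and then it has length $2$.
\end{proof}

We will see that the excess of the critical clasp is
\begin{equation}\label{eq:E}
 E(\tau,\lambda)=4\int_{\tau/2}^{v_0}R(u)\,du+4(\arcsin\tau-\beta)
 +4\lambda(\alpha-\sin\alpha).
\end{equation}
For $\tau/2<u<\tau$ it is convenient to set $Y(u)=X(v)$ if $u\le v_0$, and
$Y(u)=0$ if $u>v_0$. Then
\begin{equation}\label{eq:E2}
 \tfrac12E(\tau,\lambda)=2\lambda(\alpha-\sin\alpha)
 +2\int_{\tau/2}^{\tau}\sqrt{1+X^2+Y^2}\;du .
\end{equation}

\section{Unrolling a Rope}\label{sec:unroll}

Let $(A,B)$ be any clasp. Choose a parameter $a$, called the \emph{center}
of $A$, and fold $A$ there. That is, for $s\ge0$ write
\[
 A(a\pm s)=M(s)\pm p(s),\qquad M(s)=\bigl(m(s),z_A(s)\bigr)\in\R^2\times\R .
\]
Thus $M$ is the midpoint of a chord, and $p$ is half of the chord.
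Since $A$ has unit speed, $|p'|^2+|m'|^2+(z_A')^2=1$ almost everywhere. Let
\[
 \sigma(s)=\int_0^s\sqrt{|p'|^2+|m'|^2}
\]
be the length of the path $(p,m)$ in $\R^3\times\R^2$. The
\emph{unrolled rope} is the unit-speed plane curve $(\sigma,z_A)$, obtained by
developing the vertical cylinder over this path. Note that
$|p(s)|\le\sigma(s)$, because $p(0)=0$.

In the same way choose a center $b$ for $B$, and write
\[
 B(b\pm t)=N(t)\pm q(t),\qquad N(t)=\bigl(n(t),-z_B(t)\bigr).
\]
Let $\rho(t)$ be the length of the path $(q,n)$. The height of $N(t)$ above
$M(s)$ is
\[
 d(s,t)=-z_A(s)-z_B(t).
\]
The four squared distances $|A(a\pm s)-B(b\pm t)|^2$ are each at least $1$.
When we average them the cross terms cancel, leaving
\begin{equation}\label{eq:basic}
 |p(s)|^2+|q(t)|^2+|m(s)-n(t)|^2+d(s,t)^2\ge1 .
\end{equation}
This is the only form of the distance constraint needed for the lower bound.

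Excess length is controlled by the support functions of the unrolled ropes,
\[
 h_A(u)=\sup_{s\ge0}\bigl(X(u)\sigma(s)-z_A(s)\bigr),\qquad
 h_B(u)=\sup_{t\ge0}\bigl(X(u)\rho(t)-z_B(t)\bigr).
\]
Let $\theta(s)\in[-\pi/2,\pi/2]$ be the angle of $(\sigma',z_A')$ with the
horizontal, and let $p_1$ be the first coordinate of $p$.

\begin{lemma}\label{lem:cauchy}
For any choice of center,
\[
 \tfrac12\Ex(A)\ge\lambda(\alpha-\sin\alpha)-u_0z_A(0)+\int_{u_0}^{\tau}h_A(u)\,du .
\]
Equality holds exactly when the following three conditions do:
\begin{itemize}
\item[(a)] $h_A(u)=-z_A(0)+\int_0^\infty\bigl(X(u)\sigma'-z_A'\bigr)_+\,ds$
 for almost every $u\in(u_0,\tau)$;
\item[(b)] $\theta(s)=s/\lambda$ for almost every $s<\lambda\alpha$, and
 $\theta(s)\in[\alpha,\arcsin\tau]$ for almost every $s>\lambda\alpha$;
\item[(c)] either $\tau=1$, or $\sigma(s)=p_1(s)$ for large $s$.
\end{itemize}
The corresponding statements hold for $B$.
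\end{lemma}

\begin{proof}
The left side of (a) is always at most the right side. Since $\sigma'\ge0$,
the function $X(u)\sigma'-z_A'$ is nondecreasing in $u$. Hence for almost
every $s$,
\begin{align*}
 \int_{u_0}^\tau\bigl(X\sigma'-z_A'\bigr)_+\,du
 &=\max_{u_0\le w\le\tau}\int_w^\tau\bigl(X\sigma'-z_A'\bigr)\,du\\
 &=\max_{u_0\le w\le\tau}\cos(\arcsin w-\theta)-c\sigma'-\tau z_A' .
\end{align*}
The last maximum is at most $1$.

Near the center we can do better. If $s<\lambda\alpha$, the curvature bound
shows that $A'(a+s)$ and $A'(a-s)$ make an angle of at most $2s/\lambda$. So
\[
 \sin\theta=z_A'\le\tfrac12\bigl|A'(a+s)-A'(a-s)\bigr|\le\sin(s/\lambda),
\]
and the maximum is at most $\cos(\alpha-s/\lambda)$. The total saving is
\[
 \int_0^{\lambda\alpha}\bigl(1-\cos(\alpha-s/\lambda)\bigr)\,ds
 =\lambda(\alpha-\sin\alpha).
\]

For large $s$ we have $(\sigma',z_A')=(c,\tau)$, and the integrand in (a)
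vanishes. Integrating over $0\le s\le\ell$ with $\ell$ large, we get
\begin{align*}
 \lambda(\alpha-\sin\alpha)-u_0z_A(0)+\int_{u_0}^\tau h_A\,du
 &\le\ell-c\,\sigma(\ell)-\tau z_A(\ell)\\
 &\le\ell-c\,p_1(\ell)-\tau z_A(\ell)=\tfrac12\Ex(A).
\end{align*}
Conditions (a), (b) and (c) express equality in the three estimates used.
\end{proof}

To add the bounds for the two ropes, define for $\tau/2<u<\tau$
\[
 F_A(u)=\begin{cases}h_A(u)+h_B(v),&u\le v_0,\\ h_A(u)-z_B(0),&u>v_0,\end{cases}
\]
and define $F_B$ by exchanging $A$ and $B$. The shoulder range has length
$u_0$, so Lemma~\ref{lem:cauchy} gives
\begin{equation}\label{eq:sum}
 \tfrac12\Ex(A,B)\ge2\lambda(\alpha-\sin\alpha)
 +\int_{\tau/2}^\tau(F_A+F_B)\,du .
\end{equation}

\begin{corollary}\label{cor:model}
The critical clasp has excess $E(\tau,\lambda)$.
\end{corollary}

\begin{proof}
Take the two tips as centers. Each unrolled rope is the right half of
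$\Gamma$, so conditions (a)--(c) hold and~\eqref{eq:sum} is an equality.
By~\eqref{eq:middle} and~\eqref{eq:shoulder},
$F_A=F_B=\sqrt{1+X^2+Y^2}$. Now use~\eqref{eq:E2}.
\end{proof}

\section{Finding a Balanced Pair of Chords}\label{sec:balance}

Inequality~\eqref{eq:basic} says little if the horizontal offset $m-n$ is
large, so the centers must be chosen with care. We have two free parameters,
$a$ and $b$, and can hope to make the offset vanish for one pair of chords.
The right pair is the one corresponding to $u=\tau/2$ on the critical clasp,
where both chords have half-length
\[
 r=x(\tau/2)=\frac{\tau}{\sqrt{4+\tau^2}} .
\]
Note that $r^2\le\frac15$ and $1-2r^2=R(\tau/2)^{-2}$.

\begin{lemma}\label{lem:balance}
For any clasp there are centers $a$, $b$ and parameters $s_*$, $t_*$ with
\[
 \sigma(s_*)=\rho(t_*)=r,\qquad m(s_*)=n(t_*),\qquad
 d(s_*,t_*)\ge\sqrt{1-2r^2}.
\]
\end{lemma}

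\begin{proof}
Write $\sigma_a$ and $M_a$ to show the dependence on the center.
The function $\sigma_a(s)$ is continuous in $(a,s)$, by continuity of
translation in $L^1$, and nondecreasing in $s$.

Fix $\eta>0$. For $0\le k\le r$ there is a unique $s\ge0$ with
$\sigma_a(s)+\eta s=k$. It depends continuously on $(a,k)$ and is at most
$r/\eta$. Let $A^k(a)=M_a(s)$ be the midpoint of the corresponding chord.
Then $A^0=A$. Also $A^k(a)=A(a)$ for large $|a|$, because both ends of the
chord then lie on one ray. Define $B^k$ in the same way.

The chords involved have half-length at most $r$, so~\eqref{eq:basic} gives
\[
 |A^k(a)-B^k(b)|^2\ge1-2r^2>0 .
\]
Thus $A^r$ and $B^r$ have the same nonzero linking number as $A$ and $B$.
It follows that $B^r$ punctures the vertical cylinder above $A^r$, since
otherwise we could lift $A^r$ clear of $B^r$. At a puncture we have
$m(s)=n(t)$ and $d(s,t)\ge\sqrt{1-2r^2}$, while
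$\sigma(s)+\eta s=\rho(t)+\eta t=r$.

Height is bounded above on $B$. On $A$ it is bounded below and tends to
$+\infty$ at both ends. Since $M(s)$ is lower than $N(t)$, the parameters
$a\pm s$ lie in a bounded set independent of $\eta$. The same is true of
$b\pm t$. Passing to a convergent subsequence as $\eta\to0$ proves the lemma.
\end{proof}

\section{The Minimum Length of a Clasp}\label{sec:min}

From now on we use the centers given by Lemma~\ref{lem:balance}, and
translate horizontally so that $m(s_*)=n(t_*)=0$.

If $m$ and $n$ vanished identically, then~\eqref{eq:basic} would say that the
unrolled ropes, placed in perpendicular planes, still satisfy the distance
constraint. In general this fails, because sideways motion of the tip of $B$
carries it away from the legs of $A$. But that motion uses up length which
could have widened $B$, and so it helps us when we compare the legs of $B$
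with the tip of $A$. The next lemma makes this exchange precise.

Set $P=|p(s_*)|$ and $Q=|q(t_*)|$, both at most $r$, and define
$\epsilon_A$ and $\epsilon_B$ by
\[
 r+\epsilon_A=\sqrt{r^2+P^2-Q^2},\qquad r+\epsilon_B=\sqrt{r^2+Q^2-P^2}.
\]
Both numbers lie in $[0,\sqrt2\,r]$, and their squares add to $2r^2$. Hence
\begin{equation}\label{eq:eps}
 \epsilon_A+\epsilon_B\le0,
 \quad\text{with equality only if }\epsilon_A=\epsilon_B=0 .
\end{equation}

\begin{lemma}\label{lem:exchange}
If $s\ge s_*$ and $0\le t\le t_*$, then
\[
 |p(s)|^2+|m(s)-n(t)|^2\le\bigl(\sigma(s)+\epsilon_A\bigr)^2 .
\]
Consequently
\begin{equation}\label{eq:unrolled}
 \bigl(\sigma(s)+\epsilon_A\bigr)^2+\rho(t)^2+d(s,t)^2\ge1 .
\end{equation}
The same holds with the two ropes exchanged.
\end{lemma}

\begin{proof}
In $\R^3\times\R^2$ we have
\[
 \bigl(q(t_*),-n(t)\bigr)=\bigl(q(t),0\bigr)
 +\bigl(q(t_*)-q(t),\,n(t_*)-n(t)\bigr).
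\]
The two terms on the right have norms at most $\rho(t)$ and $r-\rho(t)$.
So $Q^2+|n(t)|^2\le r^2$. Similarly,
\[
 \bigl(p(s),m(s)-n(t)\bigr)=\bigl(p(s_*),-n(t)\bigr)
 +\bigl(p(s)-p(s_*),\,m(s)-m(s_*)\bigr).
\]
Here the first term has norm at most $\sqrt{P^2+r^2-Q^2}=r+\epsilon_A$, and
the second has norm at most $\sigma(s)-r$. This proves the first claim.
The second follows from~\eqref{eq:basic} and $|q|\le\rho$.
\end{proof}

\begin{lemma}\label{lem:F}
For every $u\in(\tau/2,\tau)$,
\[
 F_A(u)\ge\sqrt{1+X(u)^2+Y(u)^2}-\epsilon_AX(u),
\]
and likewise for $F_B$ with $\epsilon_B$.
\end{lemma}

\begin{proof}
Fix $u$, and let $(\xi,\omega,\delta)$ be the unit vector in the direction of
$(X,Y,1)$. Then $\xi=x(u)$. Since $X>X(\tau/2)>Y$, we have $\xi>r>\omega$.
By the definition of $F_A$,
\begin{equation}\label{eq:test}
 F_A(u)\ge X\sigma(s)+Y\rho(t)+d(s,t)
\end{equation}
for all $s$ and $t$, provided that $t=0$ when $u>v_0$. It suffices to find
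such a pair with
\[
 \sigma(s)\ge\xi-\epsilon_A,\qquad \rho(t)\ge\omega,\qquad d(s,t)\ge\delta ,
\]
because $X\xi+Y\omega+\delta=\sqrt{1+X^2+Y^2}$.

Suppose first that $\xi\le r+\epsilon_A$. Then $\xi\le\sqrt{2/5}<\sqrt3/2$,
so $u\le v_0$ by~\eqref{eq:v0}. The function $X(u)^2$ is convex, so
$R(u)\ge R(\tau/2)$ and $\delta\le\sqrt{1-2r^2}$. Thus the pair $(s_*,t_*)$
will do.

Now suppose that $\xi>r+\epsilon_A$. Choose $t\le t_*$ with $\rho(t)=\omega$,
taking $t=0$ if $\omega=0$. Along the segment from $(s_*,t_*)$ to $(s_*,t)$
we have
\[
 (\sigma+\epsilon_A)^2+\rho^2\le3r^2<1 .
\]
By~\eqref{eq:unrolled}, $d$ does not vanish there, so $d(s_*,t)>0$.

Next keep $t$ fixed and increase $s$ from $s_*$. As long as
$\sigma(s)+\epsilon_A\le\xi$, inequality~\eqref{eq:unrolled} gives
$d^2\ge1-\xi^2-\omega^2=\delta^2$, and so $d\ge\delta$ by continuity.
But $d(s,t)\to-\infty$ as $s\to\infty$. Hence we reach a value of $s$ with
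$\sigma(s)+\epsilon_A=\xi$ and $d(s,t)\ge\delta$, as required.
\end{proof}

\begin{theorem}\label{thm:min}
Let $0<\tau\le1$ and $0\le\lambda\le\frac12$. Every $(\tau,\lambda)$-clasp
has excess length at least $E(\tau,\lambda)$, and the critical clasp attains
this value. In particular, the critical clasp with $\lambda=\frac12$
minimizes length among thick clasps.
\end{theorem}

\begin{proof}
Combining~\eqref{eq:sum}, Lemma~\ref{lem:F} and~\eqref{eq:E2} gives
\begin{equation}\label{eq:final}
 \tfrac12\Ex(A,B)\ge\tfrac12E(\tau,\lambda)
 -(\epsilon_A+\epsilon_B)\int_{\tau/2}^\tau X\,du .
\end{equation}
The lower bound now follows from~\eqref{eq:eps}. The remaining statements
are Proposition~\ref{prop:model} and Corollary~\ref{cor:model}.
\end{proof}

\section{Uniqueness of Minimizers}\label{sec:unique}

Translating a clasp does not change its excess. When $\tau=1$, neither does
rotating it about a vertical axis. There are no other minimizers.

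\begin{theorem}\label{thm:unique}
A $(\tau,\lambda)$-clasp of excess $E(\tau,\lambda)$ is a translate of the
critical clasp, followed if $\tau=1$ by a rotation about a vertical axis.
\end{theorem}

\begin{proof}
By~\eqref{eq:final} and~\eqref{eq:eps}, we have $\epsilon_A=\epsilon_B=0$.
Equality holds in Lemma~\ref{lem:cauchy} for both ropes, and in
Lemma~\ref{lem:F} for almost every $u$.

For such a $u$ we are in the second case of the proof of Lemma~\ref{lem:F}.
Call the pair found there $(s_u,t_u)$. Equality means that
$d(s_u,t_u)=\delta$ and that~\eqref{eq:test} is an equality. Since
$\xi^2+\omega^2+\delta^2=1$, it also forces equality in~\eqref{eq:basic} and in
the estimates leading to~\eqref{eq:unrolled}. Thus
\begin{equation}\label{eq:tight}
 |q(t_u)|=\rho(t_u),\qquad
 \bigl|\bigl(p(s_u),\,m(s_u)-n(t_u)\bigr)\bigr|=\sigma(s_u),
\end{equation}
and the four distances $|A(a\pm s_u)-B(b\pm t_u)|$ all equal $1$.

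We first show that the ropes are planar near their tips. As $u$ decreases to
$\tau/2$, the length $\rho(t_u)$ tends to $r$, so~\eqref{eq:tight} gives $Q=r$.
The path $(q,n)$ on $[0,t_*]$ has length $r$, and is therefore a straight
segment with $n=0$ and $q=\rho\,e_B$ for some unit vector $e_B$.
By symmetry, $m=0$ and $p=\sigma e_A$ on $[0,s_*]$.

The second equation in~\eqref{eq:tight} now says that $(p,m)$ is straight on
$[0,s_u]$. Letting $u\to\tau$, we find that $m=0$ and $p=\sigma e_A$ wherever
$\sigma\le\tau$, and likewise for $B$. For $\tau/2<u<v_0$ the numbers $\xi$,
$\omega$ and $\delta$ are all positive. Equality of the four distances then
shows that $e_A$, $e_B$ and the vertical direction are mutually perpendicular.

Next we identify the unrolled ropes. For almost every $u\in(u_0,\tau)$, the
supremum $h_A(u)$ is attained at a point where $\sigma=x(u)$. For $u>\tau/2$
this point is $s_u$, and for $u<\tau/2$ it comes from the equality for
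$F_B(\tau-u)$. By condition (a) of Lemma~\ref{lem:cauchy}, we have
$\sin\theta\le u$ almost everywhere before this point, and $\sin\theta\ge u$
almost everywhere after it.

Together with condition (b), this shows that $\theta$ is the same function of
$\sigma$ as it is on $\Gamma$. So $(\sigma,z_A)$ is the right half of $\Gamma$
up to a vertical translation, and the same is true of $(\rho,z_B)$.
The equation $d(s_u,t_u)=\delta$ fixes their relative height.

If $\tau=1$, then $\sigma$ and $\rho$ never exceed $1$, and we have described
both ropes completely. If $\tau<1$, condition (c) shows that $m=0$ and
$p=(\sigma,0,0)$ everywhere, and similarly that $n=0$ and $q=(0,\rho,0)$.
\end{proof}

For $\tau=1$ and $\lambda=0$, formula~\eqref{eq:radius} shows that the radius
of curvature tends to zero at the tips. So the unbounded curvature found
in~\cite{CFKSW} is a feature of every minimizer for this problem.

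\section{Length Bounds for Stretched Links}\label{sec:diam}

The solution of Gehring's problem~\cite{ES,Oss} says that if two closed curves
have nonzero linking number and are at least unit distance apart, then each
has length at least $2\pi$. Theorem~\ref{thm:min} gives a companion
inequality, which becomes sharp as the link is stretched.

\begin{theorem}\label{thm:diam}
Let $A$ and $B$ be closed rectifiable curves in $\R^3$ with nonzero linking
number, at distance at least $1$ from each other. Then
\[
 \Len(A)+\Len(B)>2\diam(A\cup B)+E(1,0),
\]
and the constant $E(1,0)\approx4.263$ is best possible.
\end{theorem}

\begin{proof}
Rotate the link so that a diameter is vertical. The link then lies in the
horizontal slab bounded by the planes through the ends of this diameter.

If both ends lie on one component, that component has length at least twice
the diameter, and the other has length at least $2\pi$. This suffices,
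since the naive clasp shows that $E(1,0)\le2\pi-2$.

Otherwise, say the top end lies on $A$ and the bottom end on $B$. Cut each
curve at that point, and attach two coincident vertical rays there.
As in Section~\ref{sec:def}, we get a $(1,0)$-clasp, whose excess is
$\Len(A)+\Len(B)-2\diam(A\cup B)$. It is not the critical clasp, so
Theorems~\ref{thm:min} and~\ref{thm:unique} give the strict inequality.

For sharpness, start with the critical clasp. Choose $H_0\ge g(0)+1$ so that
both ropes are vertical outside the slab $|z|\le H_0$. Replace the rays
outside this slab by segments meeting at $(0,0,H)$ and at $(0,0,-H)$.
The resulting link satisfies the hypotheses. Its diameter is at least $2H$,
and its length is $4H+E(1,0)+O(1/H)$ as $H\to\infty$.
\end{proof}

\section{Further Directions}

The critical clasps of~\cite{CFKS} exist for rope of any stiffness $\lambda$,
while we have treated $\lambda\le\frac12$. We used this restriction to
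locate $u_0$ and, through~\eqref{eq:v0}, to keep the shoulders beyond the
balanced chords. For much stiffer rope the balanced chords would have to be
chosen closer to the tips.

One can also pull on the two ropes with different tensions. Our cancellation
in~\eqref{eq:final} uses the fact that $\epsilon_A$ and $\epsilon_B$ have the
same coefficient. Unequal tensions would call for balanced chords of
different lengths.

Finally, the critical Borromean rings of~\cite{CFKSW} are built partly from
clasp arcs, and are presumed to be minimizing. Our argument does not prove
this. The pairwise linking numbers vanish there, so the puncture in
Lemma~\ref{lem:balance} would have to be replaced by one detected by Milnor's
triple linking number.

\end{document}
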